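# The optimal constant in the Komlós–Major–Tusnády approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to leading order, how closely a random walk can be coupled with Brownian motion. For every step law with an exponential moment, the smallest uniform error up to time $n$ is $(c+o(1))\log n$, where $c$ is an explicit function of the Cramér rate function. The constant is $1/4$ for simple random walk, for the Poisson process and for the uniform empirical process. The same constant gives the exact asymptotics of the Wasserstein distance and of the Dupuis–Mao $\Gamma$-divergence between the two path laws.

## 1. Introduction

Dupuis and Mao [DM] introduced the divergence
$$G_\Gamma(\mu\|\nu)=\sup_{g\in\Gamma}\Big\{\int g\,d\mu-\log\int e^g\,d\nu\Big\}$$
to bound the effect of replacing one model by another when the two are mutually singular. One of their motivating examples is a lattice process replaced by a diffusion, and one of their main concerns is the scaling over long time horizons. The basic instance is a random walk replaced by Brownian motion. We solve this instance to leading order. Doing so requires the optimal constant in the strong approximation theorem of Komlós, Major and Tusnády.

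Let $X$ have mean $0$ and variance $1$, with $\Lambda(\theta)=\log\mathbb Ee^{\theta X}$ finite near $0$. Let $S$ be the random walk with steps distributed as $X$, and let $B$ be standard Brownian motion. For a coupling of $S$ and $B$, put
$$\Delta_n=\max_{k\le n}|S_k-B_k|.$$

**Previous results.** Komlós, Major and Tusnády [KMT] constructed a coupling with $\Delta_n=O(\log n)$. By Bártfai [Ba] and Erdős–Rényi [ER], this order is optimal unless $X$ is Gaussian. Later proofs [Ch, BG, Kr] and uniform versions [WLR] do not identify the best constant. Ye and Austern [YA] discuss the lack of usable constants and give computable bounds of order $\log^2n$.

For the uniform empirical process, known admissible constants include $100$ (Tusnády, see [CR]) and $12$ (Bretagnolle–Massart [BM]). The value $3.26$ is attributed to Rio's 1991 thesis, which I have not consulted. To my knowledge, the optimal constant was not known for any non-Gaussian law.

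**New results.** Let $I(x)=\sup_\theta(\theta x-\Lambda(\theta))$. For $z\ge0$, let $\Psi_X(-z)\le\Psi_X(z)$ be the endpoints of the interval $\{I\le z^2/2\}$. These are the relative-entropy uncertainty bounds of [DKPP] for the mean of $X$. Define
$$\boxed{\ c=\sup_{z\ne0}\frac{|\Psi_X(z)-z|}{z^2}\ }$$
The function $\Psi_X$ is continuous, nondecreasing and $O(1+z^2)$. Near $0$ it is analytic and equals $z+\frac16\mathbb EX^3z^2+O(z^3)$. Hence $c<\infty$.

**Theorem 1.**

(a) For every $\varepsilon>0$ there is $a>0$ such that, for all large $n$, some coupling satisfies
$$\mathbb E\big(\Delta_n-(c+\varepsilon)\log n\big)_+\le n^{-a}.$$

(b) Every coupling satisfies $\liminf\Delta_n/\log n\ge c$ almost surely.

(c) Some coupling satisfies $\Delta_n/\log n\to c$ almost surely.

Part (b) is the classical Erdős–Rényi obstruction. Parts (a) and (c) are new, and show that it is the only obstruction.

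**Theorem 2.** Let $\mu_n,\nu_n$ be the laws of $(S_k)_{k\le n}$ and $(B_k)_{k\le n}$. Let $\Gamma$ be the bounded functions that are 1-Lipschitz for the maximum norm, and let $W_1$ be the corresponding Wasserstein distance. Then $W_1(\mu_n,\nu_n)=(c+o(1))\log n$. If $\log b_n=o(\log n)$, then both $G_{b_n\Gamma}(\mu_n\|\nu_n)$ and $G_{b_n\Gamma}(\nu_n\|\mu_n)$ equal $(c+o(1))\,b_n\log n$.

**Theorem 3.** The empirical distribution function $F_n$ of $n$ independent uniform variables can be coupled with a Brownian bridge $B_n^0$ so that
$$\frac{\sqrt n}{\log n}\sup_{0\le s\le1}\big|\sqrt n(F_n(s)-s)-B_n^0(s)\big|\to\frac14\quad\text{in probability.}$$
For any couplings, the left side is at least $\frac14-o_P(1)$.

**Examples.** For $X=\pm1$ we have $I''=1/(1-x^2)$. For a centred Poisson(1) variable, $I''=1/(1+x)$. In both cases $I''\ge(1+|x|)^{-3/2}$, and $I''\le(1-|x|)^{-3/2}$ for $|x|<1$. Integrating twice gives $|\Psi_X(z)-z|\le z^2/4$. Since $\Psi_X(-2)=-1$, we get $c=1/4$.

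**Method.** We deform the Gaussian walk continuously into a smooth model of $S$, keeping the mean and variance fixed. The deformation is then generated by a third-order operator, which can be written as a transport velocity in many ways. At each scale we choose a way that pushes the error accumulated at coarser scales back towards zero (Sections 3 and 4). Section 5 passes from the smooth model to an arbitrary step law, and Section 6 finishes the proofs.

The multiscale viewpoint comes from [KMT]. Stein coefficients were used for strong embeddings in [Ch], and higher-order Stein kernels appear in [Fa]. The continuity equation is used as in the work of Moser and Benamou–Brenier. Averaging over shifted grids is a standard device of harmonic analysis.

## 2. Tools

Throughout, $\ell=\log n$ and $n$ is large. *Polynomially small* means $O(n^{-a})$ for some $a>0$. Auxiliary letters are local to each section. For a vector $y$ of increments, $|y|$ is the Euclidean norm and
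$$\|y\|=\max_k|y_1+\dots+y_k|.$$

Let $d_r(P,P')=\inf\mathbb E(\|Y-Y'\|-r)_+$, the infimum being over couplings. Gluing couplings gives $d_{r+s}(P,P'')\le d_r(P,P')+d_s(P',P'')$. Kantorovich duality gives
$$d_r(P,P')=\sup_{F\ 1\text{-Lipschitz}}\Big(\int F\,dP-\int F^r\,dP'\Big),\qquad F^r(y)=\max_{\|v\|\le r}F(y+v).$$
We use this formula to define $d_r$ for signed measures of mass one.

**Lemma 4.** Let $P_t$, $0\le t\le1$, be signed densities of mass one, smooth and rapidly decreasing together with $\partial_tP_t$. Suppose that $\frac d{dt}\int FP_t=\int\nabla F\cdot\mathbf j_t$ for all test functions $F$, with $\mathbf j_t$ integrable. Then
$$d_r(P_0,P_1)\le\sup_t\int(\|\mathbf j_t\|-rP_t)_+.$$
In particular, if $Y_t\sim P_t$ and $\frac d{dt}\mathbb EF(Y_t)=\mathbb E[V_t\cdot\nabla F(Y_t)]$, then $d_r(P_0,P_1)\le\sup_t\mathbb E(\|V_t\|-r)_+$.

*Proof.* The hypothesis extends to Lipschitz $F$ by approximation. If $F$ is 1-Lipschitz, then $F_t=F^{rt}$ is Lipschitz in $(t,y)$ and $F_{t+s}=(F_t)^{rs}$. So $\partial_tF_t=r\|\nabla F_t\|_*$ almost everywhere, where $\|\cdot\|_*$ is the dual norm. Hence
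$$\frac d{dt}\int F_tP_t\ge\int\|\nabla F_t\|_*(rP_t-\|\mathbf j_t\|)\ge-\int(\|\mathbf j_t\|-rP_t)_+.$$
Integrate in $t$. The last assertion follows by conditional Jensen. ∎

We also use two classical inequalities. The first is Hardy's inequality: for $v\in\ell^2(\mathbb Z)$ and $x\in\mathbb Z$,
$$\sum_{L=1,2,4,\dots}\frac1L\Big(\sum_{|u-x|\le2L}|v_u|\Big)^2\le C|v|^2.\tag{1}$$

The second is Gaussian concentration. Let $\xi$ be a $C$-Lipschitz image of a standard Gaussian vector. Let $f_k$ be seminorms with $\sum f_k(v)^2\le C|v|^2$, and let $\phi_k$ be 1-Lipschitz functions. Then, with probability at least $1-e^{-y}$,
$$\sum_k\phi_k(f_k(\xi))^2\le2\,\mathbb E\sum_k\phi_k(f_k(\xi))^2+C'y.\tag{2}$$

## 3. A cubic identity

A *field* is a family $(V_x)_{0\le x\le N}$ of quadratic forms in $w\in\mathbb R^N$. We write $V_x(\cdot,\cdot)$ for the associated bilinear forms. The *cubic form* of the field is
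$$\sum_{x=1}^N\big(V_x(w)-V_{x-1}(w)\big)w_x.$$
The field is *pinned* if $V_0=V_N=0$.

The fields $E_x^{a,+}=w_a^21_{a\le x}$ and $E_x^{a,-}=-w_a^21_{a>x}$ have cubic form $w_a^3$. Their sums $E^\pm=\sum_aE^{a,\pm}$ have a definite sign and satisfy $|E_x^\pm|\le|w|^2$, but their traces are of order $N$. The next lemma gives fields with a much smaller trace. It is essential that $3/4\le1$.

**Lemma 5.** There are fields $A^\pm$ with cubic form $\sum w_a^3$ such that, for an absolute constant $C$,
$$0\le\pm A_x^\pm(w)\le C|w|^2,\qquad|\operatorname{tr}A_x^\pm|\le\tfrac34\log N+3,$$
and $|A_y^\pm(w,1_{[1,x]})|\le C\|w\|$ for $y\in\{0,N\}$ and all $x$.

*Proof.* Let $k(a,b)=2ab/(a+b)$, with $k(0,0)=0$. Define a symmetric kernel on $\mathbb R^2$ by setting, for $a,b\ge0$,
$$\mathcal A(a,b)=\tfrac54k(a,b),\qquad\mathcal A(-a,-b)=\tfrac14k(a,b),$$
$$\mathcal A(-a,b)=-\tfrac5{16}k(2a,b)-\tfrac1{16}k(a,2b).$$
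Put $w_0=w_{N+1}=0$ and $u_j=w_{j+1}-w_j$, and define
$$A_x(w)=\sum_{i,j=0}^N\mathcal A(i-x,j-x)\,u_iu_j.$$

*Positivity.* We have $k(a,b)=2\int_0^\infty e^{-v/a}e^{-v/b}dv$. Let $f_\pm(v)=\sum_{\pm(j-x)>0}u_je^{-v/|j-x|}$. Dilation by $2$ multiplies the $L^2$ norm by $\sqrt2$, so
$$\tfrac12A_x\ge\tfrac54\|f_+\|_2^2+\tfrac14\|f_-\|_2^2-\tfrac{3\sqrt2}4\|f_+\|_2\|f_-\|_2.$$
This is nonnegative because $9/8\le5/4$.

*Cubic form.* For $x\le y\le z$, with $a=y-x$ and $b=z-y$, direct substitution gives
$$\mathcal A(a,a+b)+\mathcal A(-a,b)+\mathcal A(-b,-a-b)=\tfrac54a+\tfrac14b=-3z+(x+y+z)+\tfrac94(z-x).$$
Here $z-x$ is half the sum of the three pairwise distances. Since $\sum u_j=0$, terms depending on at most two of $x,y,z$ vanish when summed against $u_xu_yu_z$. Symmetrizing, and using $w_a=\sum_{j<a}u_j$, we get
$$\sum_xA_xu_x=-\sum_{x,y,z}\max(x,y,z)\,u_xu_yu_z=\sum_aw_a^3.$$
By summation by parts, $A^-=-A$ has the required cubic form. So does $A_x^+(w)=A_{N-x}(w_N,\dots,w_1)$.

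*Bounds.* The matrix entries of $A_x$ are integrals of $\partial_1\partial_2\mathcal A$ over unit squares. Since $|\partial_1\partial_2\mathcal A(a,b)|\le C/(|a|+|b|)$, Hilbert's inequality gives $A_x\le C|w|^2$. Next, $k(j,j)+k(j-1,j-1)-2k(j,j-1)=1/(2j-1)$, so
$$\operatorname{tr}A_x=\tfrac54\sum_{j=1}^{N-x}\frac1{2j-1}+\tfrac14\sum_{j=1}^{x}\frac1{2j-1}\le\tfrac34\log N+3.$$
The last bound follows by Abel summation, since $k(\cdot,b)$ is concave with slope in $[0,2]$. ∎

**Pinning.** Suppose $4J$ divides $N$. Put $\phi_x=(1-4Jx/N)_+$ and $\pi^x=1_{[1,x]}-\frac xN\mathbf1$. Let $w_L,w_R$ be the averages of the first and last $N/4J$ coordinates of $w$. For a field $V$, define
$$\widetilde V_x=V_x-\phi_xV_0-\phi_{N-x}V_N+w_RV_N(w,\pi^x)-w_LV_0(w,\pi^x).\tag{3}$$
This field is pinned. On the hyperplane $\sum w_a=0$, the four added terms have cubic forms $w_LV_0$, $-w_RV_N$, $w_RV_N$ and $-w_LV_0$. So $\widetilde V$ and $V$ have the same cubic form there. For $V=E^\pm$ or $A^\pm$, the last two terms of (3) are at most $CJ\|w\|^2/N$ in absolute value.

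For general $z\in\mathbb R^N$ with mean $\bar z$, we evaluate all the above fields at $w=z-\bar z\mathbf1$. We also use the pinned field $M_x^a(z)=3\bar zz_a\pi_a^x$, whose cubic form is
$$3\bar zz_aw_a=z_a^3-\bar z^3-w_a^3.\tag{4}$$

## 4. Transport for a smooth model

Fix $\delta,c_1>0$ and a smooth function $\Psi$ with $\Psi'>0$. Assume that $\psi(z)=\Psi(z)-z$ is constant near each of $\pm\infty$, and that $|\psi(z)|\le c_1z^2$.

Put $m=\lceil\delta\ell\rceil$ and $h=m^{-1/2}$. Let $g$ and $g_u$, $u\in\mathbb Z$, be independent standard normal variables. For $t\in[0,1]$, let $T_t(g)$ be $g+t\psi(hg)/h$, centred and scaled to variance one. Let $P_t$ be the law of $(T_t(g_u)/h)_{1\le u\le n'}$, where $n/m\le n'\le2n/m$. Thus $P_0$ is the law of Brownian increments over time $m$. We call $P_1$ the *model*.

**Proposition 6.** For every $\varepsilon>0$, the quantity $d_{(c_1+\varepsilon)\ell}(P_0,P_1)$ is polynomially small.

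*Proof.* By reflection we may assume that $\kappa=\psi''(0)/2$ lies in $[0,c_1]$. Fix $t$; all estimates are uniform in $t$. Constants $C$ depend only on $\delta,c_1,\Psi$. It suffices to obtain the radius $(c_1+C\varepsilon)\ell$ for small $\varepsilon$.

### Step 1: one increment

Write $\xi=T(g)$ and $\partial=d/d\xi$. The adjoint of $\partial$ under the law of $\xi$ is $\partial^*=\rho-\partial$. In the variable $g$,
$$\partial^*f=g\,f/T'-(f/T')',\qquad\rho=g/T'+T''/T'^2.$$
For centred $f$, the equation $\partial^*r=f$ is therefore solved by Stein's formula
$$r=\mathcal Sf(g)=T'(g)\int_0^1\mathbb E_{g_0}f'\big(vg+\sqrt{1-v^2}\,g_0\big)\,dv.$$

The velocity $b=h^{-1}\partial_tT_t(g)$ satisfies $\mathbb Eb=\mathbb Eb\xi=0$. The variance used to normalize $T_t$ is $1+O(h^2)$, with $t$-derivative $O(h^2)$. Hence $b=h^{-2}\tilde\psi(hg)$, where $\tilde\psi(0)$ and each derivative of $\tilde\psi-\psi$ are uniformly $O(h^2)$.

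Since $\mathbb E\mathcal Sb=\mathbb Eb\xi=0$, the function $q=\mathcal S^2b$ satisfies
$$b=\partial^{*2}q=q(\rho^2-\partial\rho)-2\rho\,\partial q+\partial^2q.$$
Each application of $\mathcal S$ gains a factor $h$. So $q$ is a function of $hg$, uniformly bounded together with each derivative, and equal to $\kappa+O(h)$ at $0$.

Put $\hat q=c_1T'^2$. These formulas show that $\partial\rho$, $q$, $\hat q$ and the first two derivatives of $q,\hat q$ are bounded. They also give
$$|q-\kappa|+|\partial\rho-1|\le Ch(1+|g|),\qquad|\xi-g|+|\rho-g|\le Ch(1+g^2),\tag{5}$$
$$|q|\rho^2\le c_1g^2+C,\qquad|\hat q\rho^2-c_1g^2|\le C\qquad\text{if }g^2\le4\ell.\tag{6}$$

Now take a copy of these variables at each site $u\in\mathbb Z$. For a test function $F(\xi_1,\dots,\xi_{n'})$ we have $\mathbb Eb_u\partial_uF=\mathbb Eq_u\partial_u^3F$. By Lemma 4, it suffices to find a random function $D$ such that, for all $F$,
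$$\sum_u\mathbb Eq_u\partial_u^3F=\sum_u\mathbb E\big(D(u)-D(u-1)\big)\partial_uF,\tag{7}$$
and such that $\mathbb E\big(\max_{0\le x\le n'}|D(x)-D(0)|-(c_1+C\varepsilon)\ell\big)_+$ is polynomially small. An average of solutions of (7) is again a solution.

### Step 2: solutions from trees

Put $\tau=\varepsilon^2$. Choose, in this order, powers of two $J\ge1/\varepsilon$, $N=2^K$ with $K\ge J/\varepsilon$, and a large $L_*\ge N$. Constants $C_N$ may also depend on $\varepsilon,J,N$, but not on $L_*$. Constants in $O(\cdot)$ may depend on all these parameters.

For $0\le i<K$ and $0\le j<J$, define a tree as follows. Put $L_k=2^iN^kL_*$. The nodes of level $k$ are the half-open cells $(\cdot,\cdot]$ of the grid
$$\tfrac jJ(L_0+\dots+L_k)+L_k\mathbb Z.$$
Stop at the first level with $L_k>n'$. The at most two cells of that level that meet $[0,n']$ are the *roots*. An *upper* node ($k\ge1$) has $N$ children. The children of a *bottom* node ($k=0$) are its sites.

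Say that $x\in Q$ is in the *margin* of $Q$ if its distance from an endpoint is less than $|Q|/4J$. Grids with different $j$ are at least $L_k/2J$ apart. So for fixed $i,k,x$, the point $x$ is in a margin for at most one $j$.

For a node or site $Q$, let $\xi_Q,g_Q,\rho_Q,\nabla_Q$ be the sums of $\xi_u,g_u,\rho_u,\partial_u$ over $Q$, divided by $|Q|^{1/2}$. Let $q_Q$ be the average of $q_u$ over $Q$. If $Q$ has children $Q_a$ of size $L$, write
$$z^Q=(\xi_{Q_a})_a,\quad g^Q=(g_{Q_a})_a,\quad\rho^Q=(\rho_{Q_a})_a,\quad w^Q=z^Q-\bar z^Q\mathbf1,\quad\nabla_a=\nabla_{Q_a}.$$
Let $\bar\nabla$ be the mean of the $\nabla_a$. The quantities $\mathcal T_Q=|Q|^{-1/2}\mathbb Eq_Q\nabla_Q^3F$ satisfy
$$\sum_a\mathcal T_{Q_a}-\mathcal T_Q=L^{-1/2}\sum_a\mathbb Eq_{Q_a}(\nabla_a^3-\bar\nabla^3)F.\tag{8}$$

Take any random weights with $\lambda_a^++\lambda_a^-+\lambda^++\lambda^-=q_{Q_a}$ for each $a$. Substitute the commuting operators $\nabla_a^*=\rho_{Q_a}-\nabla_a$ for $z_a$ in the fields of Section 3, with dimension equal to the number of children, and define
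$$D_x^Q=\sum_aM_x^a(\nabla^*)q_{Q_a}+\sum_{a,\pm}\widetilde E_x^{a,\pm}(\nabla^*)\lambda_a^\pm+\sum_\pm\widetilde A_x^\pm(\nabla^*)\lambda^\pm.$$
Place these values at the endpoints of the children, interpolate linearly, and extend by zero outside $Q$. Other fields are interpolated on $Q$ in the same way.

By the cubic identities, including (4), and two integrations by parts, (8) equals
$$\sum_u\mathbb E\big(D^Q(u)-D^Q(u-1)\big)\partial_uF.$$
For a root $Q$, the remaining term $\mathcal T_Q$ is represented by a function that rises linearly across $Q$ by the amount $\nabla_Q^{*2}q_Q$. This *root term* is bounded by $C(1+\rho_Q^2)$. By telescoping, the sum of all $D^Q$ and the root terms solves (7).

### Step 3: the weights

We choose the weights from the roots downwards, together with a main term $H^Q$ for each $D^Q$. Let $\Phi^Q$ be the sum of $H^{Q'}$ over the strict ancestors $Q'$ of $Q$. It is affine on $Q$. Put
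$$R_Q=\log(n/|Q|)+\varepsilon\ell\ge\varepsilon\ell.$$
Let $s$ be the value of $\Phi^Q/(c_1R_Q)$ at the right endpoint of $Q$, clipped to $[-1,1]$.

*Upper nodes.* Let $\chi\in[0,1]$ be a fixed smooth function of $|w^Q|^2/\tau\ell$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Write ${:}V{:}=V(w^Q)-\mathbb EV(w^Q)$. Set
$$\lambda^\pm=\kappa(1-\chi)\frac{1\mp s}2,\qquad\lambda_a^\pm=\kappa\chi\frac{1\mp s}2+\frac{q_{Q_a}-\kappa}2,$$
$$H^Q=\kappa\sum_\pm\frac{1\mp s}2\Big(\chi\,{:}E^\pm{:}+(1-\chi)\,{:}A^\pm{:}\Big).$$
The vector $z^Q$ has identity covariance. Hence $|\mathbb EE^\pm|\le N$ and, by Lemma 5, $|\mathbb EA^\pm|\le\log N$.

*Bottom nodes.* Set $\lambda^\pm=0$ and $\lambda_u^\pm=(q_u\mp s\hat q_u)/2$. With sums over $u\in Q$, put
$$H^Q(x)=\sum_{u\le x}\lambda_u^+\rho_u^2-\sum_{u>x}\lambda_u^-\rho_u^2.$$

The number $s$ depends on the variables in $Q$ only through their sum. The operators $\widetilde E(\nabla^*)$ and $\widetilde A(\nabla^*)$ differentiate only in directions preserving that sum. So $s$ is never differentiated.

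### Step 4: a good event

For an upper node $Q\ni x$, put
$$v_Q=1+\frac{\|(\xi_u)_{u\in Q}\|^2}{|Q|},\qquad Y_Q=\log N+|w^Q|^21_{\{|w^Q|^2\ge\tau\ell\}}+\sum_{y,\pm}|A_y^\pm(w^Q)|.$$
Here $y$ ranges over $0$, $N$ and the two endpoints of the child containing $x$. For a bottom node, put $v_Q=|Q|^{-1}\big(\sum_{u\in Q}(1+|g_u|)\big)^2$ and $Y_Q=\ell$.

Outside an event of polynomially small probability, the following hold for all trees, all integers $x\in[0,n']$ and all nodes containing such an $x$.

- **(G1)** For each $j$, $\ \sum_i\sum_{Q\ni x}v_Q\le C\ell$.
- **(G2)** In each tree, $\sum_{Q\ni x}Y_Q\le C\ell$. For each $i$, $\ \sum_j\sum_{Q\ni x}Y_Q1_{\{x\in\text{margin of }Q\}}\le C\ell$.
- **(G3)** Summing over upper nodes $Q\ni x$, we have $\sum|g^Q|^2\le C_N\ell$ and $\sum(|z^Q-g^Q|^2+|\rho^Q-g^Q|^2)\le C_N\ell/L_*$. The average of $|g_u|$ over any child of an upper node is at most $C\sqrt{\ell/L_*}$.
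- **(G4)** $|w^Q|^2\le2R_Q$ for upper nodes, and $|g^Q|^2\le2R_Q$ for bottom nodes.
- **(G5)** The root terms and $\sum_{Q\ni0}|H^Q(0)|$ are at most $C\varepsilon\ell$.

To prove this, fix $i$ and choose one node $Q_k\ni x$ at each upper level, with any values of $j$. Then, deterministically,
$$\sum_k|z^{Q_k}|^2\le C|\xi|^2.\tag{9}$$
Indeed, the children of $Q_k$ that miss $[x-L_{k-1},x+L_{k-1}]$ lie in the disjoint annuli $L_{k-1}<|u-x|\le L_k$. The other children are controlled by (1).

For (G1), the nodes involved have distinct dyadic sizes, and Doob's inequality gives $\mathbb Ev_Q\le C$ for upper nodes. Apply (1) and (2) with $y=3\ell$, then a union bound over $x$.

For (G2), each sum involves at most one deterministic node per level, and there are $O(1)+\ell/\log N$ levels. Apply (9), Lemma 5 and (2), using
$$|w|^21_{\{|w|^2\ge\tau\ell\}}\le4\big(|w|-\tfrac12\sqrt{\tau\ell}\big)_+^2.$$

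The first and last claims of (G3) also follow from (2). For the middle claim, pair the vector $(z^Q-g^Q)_{Q\ni x}$ with a unit vector. The result is $\sum\alpha_u(\xi_u-g_u)$, where $|\alpha|\le C$ by (9) and $\max|\alpha_u|\le2L_*^{-1/2}$. By (5) and Bernstein's inequality, it is at most $Ch(\sqrt y+y/\sqrt{L_*})$ with probability $1-e^{-y}$. Take $y=C_N\ell$ and a union bound over a $\frac12$-net of size at most $5^{N\ell}$. The same argument applies to $\rho$.

For (G4), there are at most $Cn/L$ nodes of size $L$ in each tree. The chi-squared tail bound shows that all satisfy $|g^Q|^2\le2\log(n/|Q|)+\varepsilon\ell$, except with polynomially small probability. Combine this with (G3), taking $L_*$ large.

For (G5), the variables $\rho_Q$ and $\xi_Q$ are uniformly subgaussian. This handles the boundedly many roots. It also lets us assume that $|w^Q|^2$ and $|g^Q|^2$ are below $\tau\ell$ for the $O(\ell)$ nodes containing $0$. It remains to sum terms $|{:}A{:}|=|f-a|(f+a)$, where $f=|A(w^Q)|^{1/2}$ and $a^2=\mathbb Ef^2$. The Gaussian Poincaré inequality gives $\mathbb E(f-a)^2\le2\operatorname{Var}f\le C$. So (2), with $y=\ell/K$, gives $\sum(f-a)^2\le C\ell/K$. By (G2) and Cauchy–Schwarz, $\sum|{:}A{:}|\le C\ell/\sqrt K\le C\varepsilon\ell$.

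In Steps 5 and 6 we work on this good event.

### Step 5: $D^Q$ is close to $H^Q$

We claim that
$$\sum_{Q\ni x}|D^Q(x)-H^Q(x)|\le\varepsilon\ell+C\sum_{Q\ni x}\big(Jv_Q+Y_Q1_{\{x\in\text{margin of }Q\}}\big).\tag{10}$$
We use the identity
$$\nabla_a^*\nabla_b^*\lambda=\lambda(\rho^Q_a\rho^Q_b-\nabla_a\rho^Q_b)-\rho^Q_a\nabla_b\lambda-\rho^Q_b\nabla_a\lambda+\nabla_a\nabla_b\lambda.$$

Consider first an upper node. By (5) and (G3), both $q_{Q_a}-\kappa$ and $\nabla_a\rho_b^Q-1_{a=b}$ are at most $CL_*^{-1/2}$ in absolute value. The first two derivatives of $q_{Q_a}$ are at most $CL_*^{-1/2}$, and those of $\chi$ are $o(1)$. Drop these terms and replace $\rho^Q$ by $z^Q$. By (G3), the total cost over $Q\ni x$ is at most $C_N\ell/\sqrt{L_*}\le\varepsilon\ell/2$.

What remains is $3\kappa\bar z\sum_{a\le x}w_a$ plus the expression for $H^Q$ with pinned fields. Since $\|z^Q\|^2/N\le v_Q$, formula (3) bounds its difference from $H^Q$ by the corresponding summand in (10).

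At a bottom node, the terms not quadratic in $\rho$ are $O(\sqrt\ell)$. The fields $M^a$, the last two terms of (3), and the subtraction of the mean of $\rho^Q$ together contribute at most $CJ(\sum_Q|\rho_u|)^2/|Q|\le CJv_Q$. The terms containing $\phi$ are at most $C\ell$ and vanish outside the margin. This proves (10).

### Step 6: the main terms do not build up

For an upper node, let $U_Q$ be the value at $x$ of $\frac12\max_\pm|\chi E^\pm+(1-\chi)A^\pm|$. For a bottom node, let $U_Q=\frac12|g^Q|^2$. Then $U_Q\le CY_Q$. Also $U_Q\le R_Q$, by (G4) and because $|A^\pm|\le C\tau\ell\le\varepsilon\ell$ whenever $\chi<1$.

The definitions and (6) give
$$\pm H^Q(x)\le c_1(1\mp s)U_Q+c_1\log N+e_Q.$$
Here $e_Q=O(1)$, and $e_Q=0$ at upper nodes with $\chi=0$. By (G2), at most $C/\tau$ nodes containing $x$ have $\chi\ne0$. So $\sum_{Q\ni x}e_Q=O(1)$.

Let $\omega_Q$ be the oscillation of $\Phi^Q$ across $Q$, and let $s_x$ be $\Phi^Q(x)/(c_1R_Q)$ clipped to $[-1,1]$. Then $|s-s_x|\le\omega_Q/(c_1R_Q)$, and
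$$\pm s_xR_Q+(1\mp s_x)U_Q\le R_Q.$$
It follows that
$$\big(|\Phi^Q+H^Q|(x)-c_1(R_Q+\log N)\big)_+\le\big(|\Phi^Q(x)|-c_1R_Q\big)_++\frac{\omega_QU_Q}{R_Q}+e_Q.$$
The threshold $R_Q$ increases by exactly $\log N$ from one level to the next. Iterating from the root gives
$$\Big|\sum_{Q\ni x}H^Q(x)\Big|\le c_1(1+\varepsilon)\ell+O(1)+\sum_{Q\ni x}\frac{\omega_QU_Q}{R_Q}.\tag{11}$$

If $Q$ is child number $a$ of $Q'$, then
$$\omega_Q\le\omega_{Q'}/N+C\tau\ell+C(w_a^{Q'})^2,\qquad(w_a^{Q'})^2\le Cv_Q+2v_{Q'}/N.$$
By (G1), this first gives $\omega_Q\le C\ell$. Since $N\ge1/\tau$, it then gives $\omega_Q\le C(\tau\ell+v_Q)$. By (G2), the last sum in (11) is at most $C\tau\ell/\varepsilon+C\sum_{Q\ni x}v_Q$.

### Step 7: averaging

Let $D$ be the average of the solutions from the $KJ$ trees. By (10), (11), (G1), (G2) and (G5), on the good event
$$|D(x)|\le c_1\ell+C\ell\,(\varepsilon+J/K+1/J)\le(c_1+C\varepsilon)\ell.$$
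Using (G5) in place of (11) gives $|D(0)|\le C\varepsilon\ell$.

Everywhere, $\max|D|\le O(\ell)(1+\max\rho_Q^2)$, the maximum being over nodes and sites. This has $L^2$ norm $O(\ell^2)$. By Cauchy–Schwarz, the bad event contributes a polynomially small amount. ∎

## 5. From the model to an arbitrary walk

In this section $C$ depends only on the law of $X$. Fix a small $\varepsilon>0$. We then choose parameters in the order $\gamma,\delta,\Psi,\eta,M$.

### 5.1 Sampling the walk

Cut time into *windows* of $3m$ steps, where $m=\lceil\delta\ell\rceil$. Sampling $S$ every $m$ steps gives three increments per window, which we write as $\ell d$ with $d\in\mathbb R^3$. By Cramér's theorem, $d$ satisfies a large deviation principle with speed $\ell$ and rate $\mathcal I^0(d)=\delta\sum_jI(d_j/\delta)$.

Call a window *exceptional* if the path leaves the range of its four sampled values by more than $\varepsilon\ell$. This requires both a rise and a fall of size $\varepsilon\ell$. Let $-\theta_-$ and $\theta_+$ be the endpoints of $\{\Lambda<\infty\}$.

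*Case A: one of $\theta_\pm$ is infinite.* For small $\delta$, Chernoff's bound shows that a window is exceptional with probability at most $n^{-10}$. We keep the ordinary sampling.

*Case B: both are finite.* We sample an exceptional window instead at the times of its maximum and minimum, in chronological order, and at its end.

To see how this changes the large deviations, put $\Theta(d)=\sum_j(\theta_+d_j^++\theta_-d_j^-)$. For $0<\gamma\le\varepsilon$,
$$(1-\gamma)\Theta-C_\gamma\delta\le\mathcal I^0\le\Theta.$$
By Chernoff's bound, the probability that some subdivision of a window into at most four pieces has $\Theta\ge a$ is at most $n^{-(1-\gamma)a+C_\gamma\delta+o(1)}$. An exceptional window with ordinary increments $d$ has a subdivision with $\Theta\ge\Theta(d)+(\theta_++\theta_-)\varepsilon$. Its new increments satisfy $\sum|d_j|\ge\varepsilon$. Choosing $\gamma$ and then $\delta$ small, we obtain two facts about the sampled increments:

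- **(B1)** The large deviation lower bound with rate $\mathcal I^0$ still holds at all points where $\mathcal I^0\le206$.
- **(B2)** The upper bound holds once $\mathcal I^0$ is replaced by $\min\{\mathcal I^0,(1-2\gamma)\Theta\}$ on $\{\sum|d_j|\ge\varepsilon\}$.

In both cases, we also take $\delta$ so small that $B$ oscillates by at most $\varepsilon\ell$ in a window, except with probability $n^{-10}$.

Put $Z=21/\sqrt\delta$. Choose $\Psi$ as in Section 4, with $c_1=c+\varepsilon$, such that
$$\Psi=\Psi_X\text{ near }0,\qquad|\Psi(z)-\Psi_X(z)|\le\varepsilon z^2\quad\text{for }|z|\le Z.$$
To obtain it, continue $\Psi_X$ with slope one beyond $\pm Z$, and approximate uniformly on a compact set away from $0$. The model increments have rate function $I_\Psi=\frac12(\Psi^{-1})^2$ in place of $I$. The two agree on a small interval $[-2x_0,2x_0]$.

Let $\widetilde P$ be the law of the first $n'$ sampled increments of $S$.

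**Proposition 7.** $d_{C\varepsilon\ell}(\widetilde P,P_1)\le1/n$.

To prove this, group the increments of each walk into *blocks* of $k$, where $k$ is a large fixed multiple of $3$. We may take $n'$ to be a multiple of $k$. Put $M=k\delta$ and $\bar m=km\sim M\ell$. We first couple smooth substitutes for the block sums, and then reconstruct the blocks.

### 5.2 Smooth substitutes for the block sums

Near $0$, the variable $\Psi(hg)$ has the analytic density $\sqrt{m/2\pi}\,e^{-mI(x)}(\Psi^{-1})'(x)$. When $|\operatorname{Re}z|$ is small, the region $|x|\ge x_0$ contributes an exponentially small amount to $\mathbb Ee^{zm\Psi(hg)}$. The saddle-point method at $x=\Lambda'(z)$ therefore gives
$$\Lambda_1(z):=m^{-1}\log\mathbb Ee^{zT_1(g)/h}\longrightarrow\Lambda(z)$$
uniformly on some complex disc $|z|\le\theta_0$. Shifting the contour by a small imaginary constant also gives, for each $\eta>0$, some $a_\eta>0$ with
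$$|\mathbb Ee^{i\theta T_1(g)/h}|\le e^{-a_\eta m}\qquad\text{for }|\theta|\ge\eta.\tag{12}$$

Let $f(z)=\sum f_pz^p$ be the Taylor polynomial of $\Lambda_1-\Lambda$ of degree $\lceil\ell\rceil$. The means and variances agree, so only $p\ge3$ occurs. Cauchy's estimate gives $|f_p|\le o(1)\theta_0^{-p}$. Put
$$K_t(z)=\Lambda(z)+tf(z)-z^2/4=z^2/4+O(z^3).$$
Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-\eta,\eta]$ and supported in $[-2\eta,2\eta]$. Define signed densities $r_t,p_t$ by
$$\int e^{i\theta y}r_t(y)\,dy=\chi(\theta)e^{\bar mK_t(i\theta)},\qquad p_t=r_t*N(0,\bar m/2).$$
Take $\eta$ small and then $M$ large. On $[-2\eta,2\eta]$, the transforms $\hat p_0$ and $\hat p_1$ are then within $n^{-100}$ of the characteristic functions of the block sums of the walk and of the model, respectively.

Moreover, $r_t$ is almost positive:
$$\int(1+|y|)\,r_t^-(y)\,dy\le n^{-100}.\tag{13}$$
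To see this, fix $\eta'\ll\eta$ and restrict the inversion integral to $|\theta|\le\eta$. If $|y|\le\eta'\bar m$, shift the contour to the real saddle $a$ with $K_t'(a)=y/\bar m$. This gives
$$r_t(y)=\frac{(1+o(1))\,e^{\bar m(K_t(a)-aK_t'(a))}}{\sqrt{2\pi\bar mK_t''(a)}}+O(e^{-\bar m\eta^2/10})>0.$$
If $|y|>\eta'\bar m$, shifting to $a=\pm\eta'$ gives $r_t(y)=O(e^{-\bar m\eta'^2/2})$. Integration by parts gives $r_t(y)=O(\bar m^4y^{-4})$. These bounds imply (13) for large $M$.

Let $p_t^\circ$ be the probability density obtained from $p_t$ by replacing $r_t$ with its normalized positive part.

### 5.3 Coupling the substitutes

For products of at most $n$ factors, we claim that
$$d_{\varepsilon\ell}\big((p_0^\circ)^\otimes,(p_1^\circ)^\otimes\big)\le n^{-5}.\tag{14}$$
We may assume that the number of factors is a power of two. We have
$$\frac d{dt}\int Fp_t^\otimes=\bar m\int\sum_uf(\partial_u)F\;p_t^\otimes.$$
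For a dyadic interval $Q$ with parent $Q'$, let $\partial_Q$ be the average of $\partial_u$ over $Q$. Set $\partial_{Q'}=0$ at the root. Then
$$\sum_uf(\partial_u)=\sum_Q|Q|\,(\partial_Q-\partial_{Q'})\sum_pf_p\sum_{a+b=p-1}\partial_Q^a\partial_{Q'}^b.$$
The direction $\partial_Q-\partial_{Q'}$ has partial sums bounded by $1$. Except at the root, they vanish outside $Q'$.

Integrate $\partial_Q^a\partial_{Q'}^b$ by parts against the Gaussian factor of $p_t$. Write that factor as $\sqrt{\bar m/2}\,g_u$, and let $g_Q$ be the normalized sum over $Q$. The result is a constant multiple of the Hermite polynomial $\mathbb E_{\tilde g}(g_Q+i\tilde g_Q)^a(g_{Q'}+i\tilde g_{Q'})^b$, where $\tilde g$ is an independent copy of $g$. So the coefficient of $(\partial_Q-\partial_{Q'})F$ is at most
$$2\sum_pp\,|f_p|\,(2/\bar m)^{(p-3)/2}\big(|g_Q|+|g_{Q'}|+\sqrt p\big)^{p-1}.$$
For large $M$, this has bounded $L^2$ norm. When all $|g_Q|\le10\sqrt\ell$, it is at most $o(1)(1+g_Q^2+g_{Q'}^2)$.

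By (1) and (2), the resulting velocity has $\|\cdot\|$-norm $o(\ell)$, except with probability $n^{-30}$. Its $L^2$ norm is $O(n)$. Convolve the corresponding flux with $r_t^\otimes$ and apply Lemma 4. By (13), the negative part of $r_t^\otimes$ and the passage from $p_t$ to $p_t^\circ$ cost at most $n^{-90}$. This proves (14).

### 5.4 Reconstructing the blocks

Let $\mathbf y$ be a block of either walk, and let $Y$ be its sum. Let $p,p^\circ$ be the corresponding substitutes, and let $Y_1^\circ,Y_2^\circ\sim p^\circ$.

Let $\mathcal N$ be a centred Gaussian noise of variance $\varepsilon^2\ell$. If $X$ is lattice with maximal span $\lambda$, add to it $\lceil\varepsilon\ell\rceil$ variables uniform on $[-\lambda/2,\lambda/2]$. All these variables are independent. We have $|\mathcal N|\le C\varepsilon\ell$, except with probability $n^{-10}$. We claim that
$$d_{TV}\big((Y+\mathcal N,\ Y+Y_2^\circ),\ (Y_1^\circ+\mathcal N,\ Y_1^\circ+Y_2^\circ)\big)\le n^{-10}.\tag{15}$$

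By (13), we may replace $p^\circ$ with $p$. If $\varphi$ is the characteristic function of $Y$, the difference of the two Fourier transforms is
$$\hat{\mathcal N}(a)\,\hat p(b)\,(\varphi-\hat p)(a+b).$$
It vanishes unless $|b|\le2\eta$. The region $|a|\ge20/\varepsilon$ is negligible because of the Gaussian noise. In the remaining bounded region there are three cases.

- If $|a+b|\le2\eta$, the last factor is at most $n^{-100}$.
- If $X$ is lattice and $a+b$ is within $\eta$ of a nonzero multiple of $2\pi/\lambda$, then $|\hat{\mathcal N}(a)|\le(C\eta)^{\varepsilon\ell}\le n^{-100}$ for small $\eta$.
- Otherwise $|\varphi(a+b)|\le n^{-100}$ for large $M$, by compactness for the walk and by (12) for the model.

So the two densities differ by at most $n^{-90}$ everywhere. Their masses outside $[-n^{10},n^{10}]^2$ are at most $n^{-20}$. This proves (15).

Both $\mathcal N$ and $Y_2^\circ$ have an independent Gaussian summand of variance $\varepsilon^2\ell$. Call these $G_1,G_2$, and put $U=Y+(G_1+G_2)/2$. Since $G_1-G_2$ is independent of $G_1+G_2$, the block is conditionally independent of $(Y+\mathcal N,Y+Y_2^\circ)$ given $U$.

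Now let $\Sigma$ be a walk with steps $p^\circ$. We construct blocks $\mathbf y_1,\mathbf y_2,\dots$, with cumulative sums $s_j$ and $s_0=0$. At step $j$:

1. Draw a fresh noise $\mathcal N_j$, and treat $(\Sigma_j-s_{j-1}+\mathcal N_j,\ \Sigma_{j+1}-s_{j-1})$ as a value of $(Y+\mathcal N,\ Y+Y_2^\circ)$.
2. Draw $U_j$ from the conditional law of $U$ given that value.
3. Draw $\mathbf y_j$ from the conditional law of $\mathbf y$ given $U=U_j$.

By (15) and induction, the sequence
$$(\mathbf y_1,\dots,\mathbf y_j,\ \Sigma_{j+1}-s_j,\ \Sigma_{j+2}-\Sigma_{j+1},\dots)$$
is within $jn^{-10}$ in total variation of $j$ independent blocks followed by independent substitutes. Up to the same error, $\Sigma_j-s_j$ is a difference of two noises, and $(\mathbf y_j,U_j)$ has the law of $(\mathbf y,U)$. Hence, except with probability $n^{-7}$, all $j$ satisfy
$$|\Sigma_j-s_j|+|U_j-(s_j-s_{j-1})|\le C\varepsilon\ell,\qquad|U_j|\le10\sqrt M\,\ell.\tag{16}$$
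The second bound is Chernoff's.

### 5.5 Coupling two blocks

**Lemma 8.** Let $P_n,P_n'$ satisfy large deviation principles on a finite-dimensional normed space, with speed $\ell$ and good rate functions $\mathcal I,\mathcal I'$. Let $\mathcal B$ be an open set of diameter at most $r$. Suppose that every $y\notin\mathcal B$ with $\mathcal I(y)\le6$ is at distance less than $r$ from some $y'$ with $\mathcal I'(y')<\mathcal I(y)$. Suppose the same with the roles exchanged. Then, for large $n$, some coupling has distance at most $r$ with probability at least $1-n^{-5}$.

*Proof.* Cover the compact set $\{\mathcal I\le6\}\setminus\mathcal B$ by finitely many small open balls $O_j$. We can choose them with partner balls $O_j'$ such that all distances between $O_j$ and $O_j'$ are less than $r$, and $P_n(O_j)=o(P_n'(O_j'))$. This uses only the upper bound for $P_n$, and the lower bound for $P_n'$ at the points $y'$.

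Let $A^r$ denote the closed $r$-neighbourhood of a set $A$. If $A$ misses $\mathcal B$, summing over the balls that meet $A$ gives $P_n(A)\le P_n'(A^r)+n^{-5}$. If $A$ meets $\mathcal B$, then the complement of $A^r$ misses $\mathcal B$. The exchanged argument, applied to that complement, gives the same inequality. By Strassen's theorem [St], these inequalities imply the required coupling. ∎

**Lemma 9.** Let $|u|,|u'|\le10\sqrt M$ and $|u-u'|\le C\varepsilon$. A block of the walk given $U=u\ell$ and a block of the model given $U=u'\ell$ can be coupled so that $\|\mathbf y-\mathbf y'\|\le C'\varepsilon\ell$, except with probability $n^{-5}$. This holds uniformly in $u,u'$, and $C'$ depends only on $C$ and the law of $X$.

*Proof.* By compactness, it suffices to treat convergent sequences of pairs $(u,u')$. We use the same letters for the limits. First consider Case A.

Write $\mathbf y=\delta\ell(x_1,\dots,x_k)$ and $U-Y=\ell v$. Conditioning on $U$ reweights the block law by a Gaussian function of $Y$. By Varadhan's lemma, the conditional rate function on the hyperplane $v+\delta\sum x_i=u$ is
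$$\frac{(v-\varepsilon^2\theta/2)^2}{\varepsilon^2}+\delta\sum_iI^\theta(x_i),\qquad I^\theta(x)=I(x)-\theta x+\Lambda(\theta),\tag{17}$$
where $\varepsilon^2\theta/2+M\Lambda'(\theta)=u$. For the model, replace $I,u,\theta$ by $I_\Psi,u',\theta'$.

For large $M$, we have $|\theta|,|\theta'|\le20/\sqrt M$ and $|\theta-\theta'|\le C\varepsilon/M$. Each summand of (17) has a unique zero and, where finite, increases strictly away from it. For the model this holds because $|I_\Psi'|$ is bounded below outside $[-x_0,x_0]$. The two minimizers are within $C\varepsilon$ of each other. We take $\mathcal B$ to be a ball of radius $C\varepsilon$ containing both.

Take a point for either law with rate in $(0,6]$. Its rate without the tilt is at most $6+\theta u\le206$. We move it to a point for the other law, one coordinate at a time, without increasing any summand.

- Translate $v$ by $\varepsilon^2(\theta'-\theta)/2$.
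- If $|x_i|\le x_0$, replace it by $\Lambda'(\theta')+e^{-C|\theta-\theta'|}(x_i-\Lambda'(\theta))$. Since $\log I''$ is Lipschitz near $0$, the translation multiplies the summand by at most $e^{C|\theta-\theta'|}$. By convexity, the contraction compensates. These moves total at most $CM|\theta-\theta'|\le C\varepsilon$.
- If $|x_i|>x_0$, write its untilted rate as $z_i^2/2$, with $z_i$ of the same sign as $x_i$. Then $|z_i|\le Z$, and $x_i$ equals $\Psi_X(z_i)$ or $\Psi(z_i)$, according to the law. Replace it by the value of the other function at $(1-\gamma')z_i$. For small $\gamma'$, independent of $M$, this moves $x_i$ by at most $2\varepsilon z_i^2$. It lowers the untilted rate by a fixed amount, which exceeds the $O(M^{-1/2})$ effect of the tilts. These moves total at most $2\varepsilon\delta\sum z_i^2\le C\varepsilon$.

The new point misses its hyperplane by at most $C\varepsilon$. Correct this by moving coordinates whose deviation has the sign of the excess towards their minimizers. Finally, contract slightly towards the minimizer, so that the decrease in rate is strict. Lemma 8 now applies.

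In Case B, the block sum is unchanged by the resampling, so the normalization in (17) is the same. We use (B1) for lower bounds and (B2) for upper bounds. Only one extra move is needed. If a window of the starting point has rate $(1-2\gamma)\Theta(d)$, first replace $d$ by $(1-3\gamma)d$. Its ordinary rate is then at most $(1-3\gamma)\Theta(d)$. For large $M$, the saving $\gamma\Theta(d)$ exceeds the change in the tilt. These moves total at most $C\gamma\le C\varepsilon$. ∎

*Proof of Proposition 7.* By (14), couple the two substitute walks to within $2\varepsilon\ell$, except with probability $n^{-5}$. Run the reconstruction of §5.4 on both. By (16), $|U_j-U_j'|\le C\varepsilon\ell$, so we can draw the two blocks at step $j$ from the coupling of Lemma 9. This does not change the law of either reconstruction.

The block endpoints stay within $C\varepsilon\ell$ of each other by (16), and Lemma 9 controls the interiors. The total failure probability, including the total variation errors, is $O(n^{-4})$. The maxima of both walks have $L^2$ norm $O(\sqrt n)$, so Cauchy–Schwarz finishes the proof. ∎

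## 6. Proofs of the theorems

**Theorem 1(a).** By Propositions 6 and 7, $d_{(c+C\varepsilon)\ell}(\widetilde P,P_0)$ is polynomially small. Take a corresponding coupling, and draw $S$ and $B$ from their conditional laws given the sampled values.

Except with probability $O(n^{-9})$, two things hold in every window. The walk stays within $\varepsilon\ell$ of the range of its sampled values, and $B$ oscillates by at most $\varepsilon\ell$. Then $\Delta_n$ exceeds the sampled error by at most $2\varepsilon\ell$. Cauchy–Schwarz handles the remaining event. ∎

**Theorem 1(b) and Theorem 2.** Fix $z>0$ and $\eta\in(0,1)$; negative $z$ is symmetric. Cut $[0,n]$ into disjoint intervals of length $w=\lfloor2\ell/z^2\rfloor$. Let $F$ be half the $\lceil n^\eta\rceil$-th largest increment of a path over these intervals. Then $F$ is 1-Lipschitz.

By Cramér's theorem, for $x>0$ the number of increments of $S$ that are at least $wx$ is binomial with mean $n^{1-2I(x)/z^2+o(1)}$. Binomial tail bounds give
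$$\frac{F(S)}\ell\to\frac{\Psi_X(z\sqrt{1-\eta})}{z^2},\qquad\frac{F(B)}\ell\to\frac{z\sqrt{1-\eta}}{z^2},$$
and each fixed deviation has probability at most $2e^{-n^\eta}$. Since $\Delta_n\ge|F(S)-F(B)|$, part (b) follows from Borel–Cantelli, on letting $\eta\to0$ and optimizing over $z$.

For Theorem 2, truncate $F$ at $\pm C\ell$ and use $\pm b_nF$ as test functions. Since $b_n\ell=o(n^\eta)$, the deviations are negligible in both the mean and the exponential moment. This gives the lower bounds for both divergences. The upper bounds follow from Theorem 1(a) and the inequality $G_{b\Gamma}\le bW_1$, which is Jensen's. The same inequality gives the lower bound for $W_1$. ∎

**Theorem 1(c).** We remove accumulated errors at a small cost in entropy, in the spirit of the transport–entropy decomposition of [DM].

Concatenate independent pieces of lengths $2^j$, with a gap of length $\lceil e^{\sqrt j}\rceil$ after piece $j$. Couple each piece and each gap by part (a), letting $\varepsilon$ decrease slowly on the pieces. By Borel–Cantelli, the error created in piece $j$ is at most $(c+o(1))\log2^j$, and that created in gap $j$ is $O(\sqrt j)$.

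During gap $j$, add to $B$ a constant drift whose total is the current discrepancy, truncated at $\pm j^2$. The truncation is eventually inactive. So the resulting process $\widetilde B$ satisfies $\limsup\max_{k\le n}|S_k-\widetilde B_k|/\log n\le c$.

The drift is adapted and has energy at most $\sum j^4e^{-\sqrt j}<\infty$. By Girsanov's theorem, the laws of $(\widetilde B_k)$ and $(B_k)$ are equivalent. They therefore agree on the tail $\sigma$-field, which is trivial by the Hewitt–Savage law. Two sequences whose laws agree on the tail $\sigma$-field can be coupled to coincide eventually [Go]. So we may replace $\widetilde B$ by a true Brownian motion. Together with (b), this proves (c). ∎

**Theorem 3.** For the lower bound, write $\sqrt nB_n^0(t/n)=B_t-tB_n/n$. By the argument for part (b), with probability tending to one this process falls by $(1-o(1))\ell$ on some interval of length $\ell/2$. On the same interval, $nF_n(t/n)-t$ falls by at most $\ell/2$. So the error at one of the two endpoints is at least $(\frac14-o(1))\ell$.

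For the upper bound, let $\Pi$ be a unit Poisson process and let $T$ be its $(n+1)$-th jump time. We may take $nF_n(s)=\Pi(sT)$ for $s<1$. Theorem 1(a), with $c=1/4$, couples $\Pi(t)$ with $Y(t)=t+B_t$. It applies in continuous time because the oscillations on unit intervals are uniformly $o_P(\ell)$.

We apply it in a bounded number of stages. Let $r=n-\Pi(t)$ be the current deficit.

- While $r>n^\varepsilon$, couple for time $\lfloor r-r^{2/3}\rfloor$. Then couple over a gap of length $\lceil\ell^3\rceil$, adding a drift that cancels the discrepancy, truncated at $\pm\ell$. This leaves a deficit $(1+o_P(1))r^{2/3}$.
- Once $r\le n^\varepsilon$, couple for a final time $2r$.

The drifts have energy $O(1/\ell)$, so they change the law of $Y$ by $o(1)$ in total variation.

With probability tending to one, $|\Pi-Y|\le(\frac14+\varepsilon)\ell$ throughout, and $|\Pi-Y|\le\varepsilon\ell$ in the final stage. That stage contains both $T$ and the first time $\zeta$ at which $Y=n$. Hence $|\Pi(\zeta)-n|\le\varepsilon\ell$, and the law of large numbers gives $|T-\zeta|\le2\varepsilon\ell$. The Brownian modulus of continuity then yields
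$$\sup_s|nF_n(s)-Y(s\zeta)|\le(\tfrac14+C\sqrt\varepsilon)\ell.$$

By Williams' time reversal [Wi], given $\zeta$, the process $n-Y(\zeta-v)$ is a three-dimensional Bessel bridge from $0$ to $n$. It is therefore the Euclidean norm of $(nv/\zeta,0,0)+\mathbf b(v)$, where $\mathbf b$ is a three-dimensional Brownian bridge on $[0,\zeta]$. With probability tending to one, $|\mathbf b(v)|^2\le(1+v)\sqrt\ell$ for all $v$. The norm then differs from the first coordinate by $O(\sqrt\ell)$. Thus
$$Y(s\zeta)-ns=\sqrt\zeta\,B_n^0(s)+O(\sqrt\ell)$$
for a standard bridge $B_n^0$. Finally, $\sqrt\zeta-\sqrt n=O_P(1)$. Letting $\varepsilon\to0$ slowly completes the proof. ∎

**Scope.** The results are asymptotic: the proof gives no useful rate for the $o(1)$ terms. It covers independent, identically distributed real steps, and does not address state-dependent jump processes.
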